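\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,geometry}
\allowdisplaybreaks
\newcommand{\RR}{\mathbb R}
\newcommand{\ml}{\mathcal L}
\newcommand{\md}{\mathcal D}
\newcommand{\me}{\mathcal E}
\newcommand{\mf}{\mathcal F}
\newcommand{\mi}{\mathcal I}
\newcommand{\mc}{\mathcal C}
\newcommand{\mv}{\mathcal V}
\newcommand{\ms}{\mathcal S}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\nn}{\mathbf n}
\newcommand{\Tm}{T_{\max}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}
\title[Critical mass for finite-time blowup]{The critical mass for finite-time blowup in a four-dimensional chemotaxis model with indirect signal production}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the fully parabolic chemotaxis system
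\begin{align*}
\partial_t u&=\dv(\nabla u-u\nabla w),\\
\tau_1\partial_t v&=\Delta v-v+u,\\
\tau_2\partial_t w&=\Delta w-w+v,
\end{align*}
with Neumann boundary conditions in an arbitrary smooth bounded domain $\Omega\subset\RR^4$, and show that the cell mass $M_c=32\pi^2$ is the exact threshold for finite-time blowup. Solutions with mass $M\le M_c$ are global, and they are bounded if $M<M_c$. For every $M>M_c$, an open set of initial data leads to collapse in finite time. When $M_c<M<2M_c$, infinite-time blowup does not occur, and every solution starting below the least stationary energy blows up in finite time. With Dirichlet conditions for the chemicals, and in the whole space, we obtain finite-time blowup for every $M>64\pi^2$. To our knowledge, finite-time blowup for this system in dimension four was so far known only for radial solutions in a ball with $M>64\pi^2$. The main tool is a logarithmic lower bound for the Liapunov functional on almost stationary states, which requires no symmetry.
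\end{abstract}
\maketitle

\section{Introduction}

This paper deals with a chemotaxis model in which the cells do not secrete their attractant themselves. Cells with density $u$ release a diffusing precursor with concentration $v$. The precursor generates the chemoattractant $w$, and the cells move up the gradient of $w$. The model reads
\begin{subequations}\label{sys}
\begin{align}
\partial_t u&=\dv(\nabla u-u\nabla w)&&\text{in }(0,\infty)\times\Omega,\label{s1}\\
\tau_1\partial_t v&=\Delta v-v+u&&\text{in }(0,\infty)\times\Omega,\label{s2}\\
\tau_2\partial_t w&=\Delta w-w+v&&\text{in }(0,\infty)\times\Omega,\label{s3}
\end{align}
with the boundary conditions
\begin{equation}\label{bc}
\nabla u\cdot\nn=\nabla v\cdot\nn=\nabla w\cdot\nn=0\qquad\text{on }(0,\infty)\times\partial\Omega
\end{equation}
\end{subequations}
and the initial conditions
\begin{equation}\label{ic}
(u,v,w)(0)=(u_0,v_0,w_0)\qquad\text{in }\Omega.
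\end{equation}
Here $\Omega\subset\RR^4$ is a bounded domain with smooth boundary, and $\tau_1,\tau_2>0$. The cell mass $M=\|u(t)\|_{L_1(\Omega)}$ is conserved.

The analysis of \eqref{sys} was initiated by Fujie and Senba \cite{FS17}. They found a Liapunov functional, proved boundedness in dimensions at most three, and identified dimension four as critical. In that dimension they proved boundedness for $M<64\pi^2$ in two situations: for radial solutions in a ball, and under the mixed boundary conditions
\begin{equation}\label{mixed}
(\nabla u-u\nabla w)\cdot\nn=v=w=0\qquad\text{on }(0,\infty)\times\partial\Omega.
\end{equation}
For \eqref{mixed} in convex domains, they later constructed unbounded solutions for $M\in(64\pi^2,\infty)\setminus64\pi^2\mathbb N$, leaving open whether the blowup time is finite \cite{FS19}. In $\RR^4$, Hosono and Lauren\c cot \cite{HL} proved global existence for $M<64\pi^2$ and pointed out the lack of any result on finite-time blowup.

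Finite-time blowup has since been obtained by Mao, Liu, and Li for radial solutions in a ball. They treated dimensions five and higher in \cite{MLL1}, a variant with one elliptic equation in dimension four in \cite{MLL2}, and very recently the system \eqref{sys} itself in dimension four, with $\tau_1=\tau_2=1$ and $M>64\pi^2$, in \cite{MLL3}. The last paper is the closest to ours. Its arguments rely on the radial cumulative mass function. We know of no result on finite-time blowup for \eqref{sys} without radial symmetry, and of none identifying the critical mass of \eqref{sys} in a general domain. We settle both questions.

For $M>0$, let $\mi_M$ be the set of nonnegative triples $(u_0,v_0,w_0)\in C(\bar\Omega)\times C^2(\bar\Omega)\times C^2(\bar\Omega)$ such that $\nabla v_0\cdot\nn=\nabla w_0\cdot\nn=0$ on $\partial\Omega$ and $\|u_0\|_{L_1(\Omega)}=M$. By the local theory in \cite[Section~4]{FS17}, such data give rise to a unique classical solution on a maximal interval $[0,\Tm)$. It is smooth and positive for $t>0$, and $(u,v,w)$ is continuous at $t=0$ in $C(\bar\Omega)\times C(\bar\Omega)\times W^2_2(\Omega)$. If $\Tm<\infty$, then $u$ is unbounded. We set
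\[
M_c:=32\pi^2
\]
and first describe what happens up to this value.

\begin{theorem}\label{T1}
Let $(u_0,v_0,w_0)\in\mi_M$.
\begin{enumerate}
\item[(a)] If $M<M_c$, then $\Tm=\infty$ and $(u,v,w)$ is bounded in $(0,\infty)\times\Omega$.
\item[(b)] If $M=M_c$, then $\Tm=\infty$.
\end{enumerate}
\end{theorem}

Our main result is that finite-time blowup occurs for every larger mass, in every domain.

\begin{theorem}\label{T2}
Let $p\in\bar\Omega$ and $\delta>0$. Assume that $M>M_c$ if $p\in\partial\Omega$, and that $M>2M_c$ if $p\in\Omega$. There is a nonempty open subset of $\mi_M$ on which $\Tm<\delta$. For these data, $u(t)$ converges weakly as $t\to\Tm$ to a measure on $\bar\Omega$ having an atom of mass at least $M_c$ in $B_\delta(p)$.
\end{theorem}

Below twice the critical mass we can say more. Let $\ml$ be the Liapunov functional \eqref{L}, and let $\ms_M\subset\mi_M$ be the set of stationary solutions with mass $M$.

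\begin{theorem}\label{T3}
Let $M\in(M_c,2M_c)$ and $(u_0,v_0,w_0)\in\mi_M$.
\begin{enumerate}
\item[(a)] If $\Tm=\infty$, then $(u,v,w)$ is bounded in $(0,\infty)\times\Omega$.
\item[(b)] The number $\Lambda_M:=\inf_{\ms_M}\ml$ is finite, and $\Tm<\infty$ whenever $\ml(u_0,v_0,w_0)<\Lambda_M$.
\end{enumerate}
\end{theorem}

The level $\Lambda_M$ cannot be raised, since stationary solutions are global. Our last result answers the questions left open in \cite{FS19,HL} and shows that the condition $M<64\pi^2$ for global existence in \cite{FS17,HL} cannot be replaced by a larger bound.

\begin{theorem}\label{T4}
Let $M>64\pi^2$. Consider \eqref{s1}--\eqref{s3}
\begin{enumerate}
\item[(a)] in a smooth bounded domain $\Omega\subset\RR^4$ with the boundary conditions \eqref{mixed}, or
\item[(b)] in $\Omega=\RR^4$.
\end{enumerate}
In both cases there are smooth nonnegative initial data with cell mass $M$ whose solution blows up in finite time.
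\end{theorem}

We do not decide whether all solutions are bounded when $M=M_c$, nor whether infinite-time blowup can occur when $M\ge2M_c$. Also, our general blowup criterion, Proposition~\ref{P5}, restricts the initial mass in small balls, which the radial criterion of \cite{MLL3} does not.

Our starting point is the method used by Lauren\c cot and Stinner \cite{LS} for a planar model with moving and static individuals, which builds on \cite{HW,La}. It has three steps. First, eliminating the intermediate unknown yields a damped second-order equation for $w$, and hence a Liapunov functional containing $\|\partial_tw\|_{L_2}^2$. For \eqref{sys}, this is the functional of \cite{FS17}. Second, the functional is bounded from below on stationary solutions. Third, it tends to $-\infty$ along concentrating data, chosen so that the additional term stays bounded. This comparison produces unbounded solutions but gives no information on the blowup time. We make the second step quantitative: the functional is bounded from below by $-C\ln(2+\me)$, where $\me$ measures the failure of the stationary equations. Deducing finite-time blowup from an inequality between energy and dissipation goes back to Winkler \cite{Wi}, see also \cite{MW}. For radial solutions, the logarithmic form of the inequality and a time-integrated bound on the elliptic residual are due to \cite{MLL3}. What is new here is the inequality without symmetry, up to a curved boundary. Its proof combines the symmetrization of \cite{SS} with a quantitative version of the blowup analysis of Liouville equations \cite{BM,LSh,Li}.

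In Section~\ref{S2} we derive the Liapunov functional, control $\me$ by its dissipation, and expand the Green function. Theorem~\ref{T1} is proved in Section~\ref{S3}. Section~\ref{S4} contains the logarithmic lower bound. Theorems~\ref{T2}, \ref{T3}, and~\ref{T4} are deduced from it in Sections~\ref{S5}, \ref{S6}, and~\ref{S7}, respectively.

\section{A Liapunov functional}\label{S2}

We write $\|\cdot\|_q$ for the norm of $L_q(\Omega)$, $d(x):=\operatorname{dist}(x,\partial\Omega)$, $\ln_+:=\max\{\ln,0\}$, and
\[
\kappa:=\frac1{8\pi^2},\qquad\text{so that }\ \kappa M_c=4.
\]
Let $A:=\mathrm{id}-\Delta$ with Neumann boundary conditions. The classical Gaussian bounds for the heat kernel and its derivatives give, for $1\le q\le q'\le\infty$ and $t>0$,
\begin{equation}\label{heat}
\begin{split}
\|e^{-tA}z\|_{q'}+t^{\frac12}\|\nabla e^{-tA}z\|_{q'}+t\|Ae^{-tA}z\|_{q'}&\le Ct^{-\frac2q+\frac2{q'}}e^{-\frac t2}\|z\|_q,\\
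t^{\frac12}\|e^{-tA}\dv\mathbf z\|_{q'}&\le Ct^{-\frac2q+\frac2{q'}}e^{-\frac t2}\|\mathbf z\|_q,
\end{split}
\end{equation}
where $\mathbf z\cdot\nn=0$ on $\partial\Omega$. We define
\begin{align}
\ml(u,v,w)&:=\int_\Omega(u\ln u-uw)\dd x+\frac12\|Aw\|_2^2+\frac{\tau_1}{2\tau_2}\|v-Aw\|_2^2,\label{L}\\
\mf(u)&:=\int_\Omega u\ln u\dd x-\frac12\|A^{-1}u\|_2^2.\notag
\end{align}
As in \cite{HL}, completing the square gives
\begin{equation}\label{LF}
\ml(u,v,w)\ge\mf(u),\qquad \ml(u,A^{-1}u,A^{-2}u)=\mf(u).
\end{equation}
Along a solution, we write $\ml(t)$ for the value of $\ml$ and $\mu_t(E):=\int_{E\cap\Omega}u(t)\dd x$.

\begin{lemma}\label{L21}
For $t\in(0,\Tm)$,
\begin{equation}\label{dL}
-\frac{\mathrm d\ml}{\mathrm dt}=\md:=\int_\Omega u|\nabla(\ln u-w)|^2\dd x+(\tau_1+\tau_2)\|\partial_tw\|_{W_2^1}^2.
\end{equation}
Moreover, for $s,t\in[0,\Tm)$ and every Lipschitz function $\zeta$,
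\begin{equation}\label{flux}
\Big|\int_\Omega(u(t)-u(s))\zeta\dd x\Big|\le\sqrt M\,\|\nabla\zeta\|_\infty\Big|\int_s^t\sqrt\md\Big|.
\end{equation}
In particular, for $x\in\bar\Omega$ and $r>0$,
\begin{equation}\label{balls}
\mu_t(B_r(x))\le\mu_s(B_{2r}(x))+\frac{\sqrt M}r\Big|\int_s^t\sqrt\md\Big|.
\end{equation}
\end{lemma}

\begin{proof}
With $\mathbf j:=u\nabla(\ln u-w)$, equation \eqref{s1} reads $\partial_tu=\dv\mathbf j$. Hence
\[
\frac{\mathrm d}{\mathrm dt}\int_\Omega(u\ln u-uw)\dd x=-\int_\Omega u|\nabla(\ln u-w)|^2\dd x-\int_\Omega u\,\partial_tw\dd x.
\]
Eliminating $v$ gives $u=\tau_1\tau_2\partial_t^2w+(\tau_1+\tau_2)A\partial_tw+A^2w$, so that
\[
\int_\Omega u\,\partial_tw\dd x=\frac12\frac{\mathrm d}{\mathrm dt}\big(\tau_1\tau_2\|\partial_tw\|_2^2+\|Aw\|_2^2\big)+(\tau_1+\tau_2)\|\partial_tw\|_{W_2^1}^2.
\]
Since $\tau_2\partial_tw=v-Aw$, this is \eqref{dL}. The other two assertions follow from $\|\mathbf j\|_1\le\sqrt{M\md}$.
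\end{proof}

The stationary equations are $\nabla(\ln u-w)=0$ and $w=A^{-2}u$. We measure their failure by
\[
\me(u,w):=\int_\Omega u|\nabla(\ln u-w)|^2\dd x+\|w-A^{-2}u\|_{W_8^1}^2.
\]
The last term involves $\partial_tv$, which does not appear in $\md$. It is nevertheless controlled after integration in time. Note first that \eqref{s2} implies
\begin{equation}\label{vL1}
\|v(t)\|_1\le\max\{M,\|v_0\|_1\}.
\end{equation}

\begin{lemma}\label{L22}
Assume that $\|v_0\|_1\le K$. There is $C$, depending only on $\Omega,\tau_1,\tau_2,M$, and $K$, such that
\[
\int_s^t\me(u,w)\le C\Big(s^{-3/2}+\int_0^t\md\Big),\qquad0<s<t<\Tm.
\]
\end{lemma}

\begin{proof}
We have $w-A^{-2}u=-\tau_1A^{-2}\partial_tv-\tau_2A^{-1}\partial_tw$. Both $W^4_{8/7}(\Omega)$ and $W^3_2(\Omega)$ embed in $W^1_8(\Omega)$, and therefore
\[
\me(u,w)\le C\big(\md+\|\partial_tv\|_{8/7}^2\big).
\]
The function $z:=\partial_tv$ solves $\tau_1\partial_tz+Az=\dv\mathbf j$, with $\tau_1z=u-Av$ at time $s/2$. By Duhamel's formula, \eqref{heat}, and \eqref{vL1},
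\[
\|z(t')\|_{8/7}\le C\Big(t'-\frac s2\Big)^{-5/4}+C\int_{s/2}^{t'}(t'-s')^{-3/4}e^{-(t'-s')/(2\tau_1)}\sqrt{\md(s')}\dd s'.
\]
We take the norm in $L_2(s,t)$ and apply Young's inequality for convolutions.
\end{proof}

Let $G$ be the kernel of $A^{-2}$. It is symmetric and nonnegative, and
\[
\|A^{-1}u\|_2^2=\iint_{\Omega\times\Omega}G(x,y)u(x)u(y)\dd x\dd y.
\]
Fix $d_0\in(0,1)$ such that the $2d_0$-neighborhood of $\partial\Omega$ in $\RR^4$ is tubular. If $y\in\Omega$ and $d(y)<d_0$, let $y^*$ be the reflection of $y$ across $\partial\Omega$. Otherwise, let $y^*$ be a fixed point at distance one from $\Omega$. We set
\[
\Gamma(x,y):=-\kappa\ln|x-y|-\kappa\ln|x-y^*|.
\]

\begin{lemma}\label{L23}
There is $C$, depending only on $\Omega$, such that for $x,y\in\Omega$,
\begin{gather}
\|G(\cdot,y)-\Gamma(\cdot,y)\|_{W^1_8}\le C,\qquad|\nabla_x\Gamma(x,y)|\le\frac C{|x-y|},\label{G1}\\
G(x,y)\le\kappa\ln_+\frac1{|x-y|}+\kappa\ln_+\frac1{\max\{|x-y|,d(y)\}}+C,\label{G2}\\
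G(x,y)\ge\max\Big\{\kappa\ln\frac1{|x-y|},\ 2\kappa\ln\frac1{|x-y|+2d(y)}\Big\}-C.\label{G3}
\end{gather}
\end{lemma}

\begin{proof}
If $d(y)<d_0$, then $\max\{|x-y|/3,d(y)\}\le|x-y^*|\le|x-y|+2d(y)$. Since $W^1_8(\Omega)\subset L_\infty(\Omega)$, it thus suffices to prove the first bound in \eqref{G1}. The function
\[
\Gamma_1:=-\Delta_x\Gamma=2\kappa\big(|x-y|^{-2}+|x-y^*|^{-2}\big)
\]
satisfies $-\Delta_x\Gamma_1=\delta_y$ in $\Omega$. We claim that
\begin{equation}\label{normal}
|\nabla_x\Gamma\cdot\nn|\le C,\qquad|\nabla_x\Gamma_1\cdot\nn|\le C|x-y|^{-2},\qquad x\in\partial\Omega.
\end{equation}
This is clear if $d(y)\ge d_0$. Otherwise, let $p=(y+y^*)/2\in\partial\Omega$ and $r=|x-y|$. Then $d(y)\le r$, $|x-p|\le2r$, and $r/3\le|x-y^*|\le3r$. As $\partial\Omega$ is smooth,
\begin{align*}
(x-y)\cdot\nn(x)+(x-y^*)\cdot\nn(x)&=2(x-p)\cdot\nn(x)=O(r^2),\\
|x-y^*|^2-r^2&=-4d(y)(x-p)\cdot\nn(p)=O(r^3).
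\end{align*}
Consequently, $(x-y)\cdot\nn\,|x-y|^{-k}+(x-y^*)\cdot\nn\,|x-y^*|^{-k}=O(r^{2-k})$ for $k\in\{2,4\}$, which is \eqref{normal}.

Recall that the weak Neumann operator $A$ is an isomorphism from $W^1_q(\Omega)$ onto $W^1_{q/(q-1)}(\Omega)'$ for $1<q<\infty$, see \cite{Am}. The function $E_1:=A^{-1}\delta_y-\Gamma_1$ solves $E_1-\Delta E_1=-\Gamma_1$ with Neumann data $-\nabla\Gamma_1\cdot\nn$. Uniformly in $y$, these data are bounded in $L_{8/7}(\Omega)$ and $L_{6/5}(\partial\Omega)$, hence in $W^1_{8/3}(\Omega)'$. So $E_1$ is bounded in $W^1_{8/5}(\Omega)\subset L_{8/3}(\Omega)$. Next, $E:=G(\cdot,y)-\Gamma(\cdot,y)$ solves $E-\Delta E=E_1-\Gamma$ with Neumann data $-\nabla\Gamma\cdot\nn$. These data are bounded in $L_{8/3}(\Omega)$ and $L_\infty(\partial\Omega)$, hence in $W^1_{8/7}(\Omega)'$. So $E$ is bounded in $W^1_8(\Omega)$.
\end{proof}

\section{Global solutions for small values of $M$}\label{S3}

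In this section, constants may depend on the initial data. The variation-of-constants formulas for \eqref{s2} and \eqref{s3} give
\begin{equation}\label{wrep}
w(t)=w^0(t)+\frac1{\tau_1\tau_2}\int_0^t\int_0^s\exp\Big[-\Big(\frac{s'}{\tau_1}+\frac{s-s'}{\tau_2}\Big)A\Big]u(t-s)\dd s'\dd s,
\end{equation}
where $w^0$ depends only on $(v_0,w_0)$ and is bounded in $W^1_\infty(\Omega)$. We first show that unboundedness requires the concentration of the mass $M_c$.

\begin{lemma}\label{L31}
Assume that there are $m<M_c$, $r\in(0,1)$, and $t_0<\Tm$ such that $\mu_t(B_r(x))\le m$ for all $x\in\bar\Omega$ and $t\in[t_0,\Tm)$. Then $\Tm=\infty$ and $(u,v,w)$ is bounded.
\end{lemma}

\begin{proof}
Let $t\ge t_0$, and choose $\beta>1$ with $\beta\kappa m<4$. We set
\[
P(x):=\kappa\int_\Omega\ln_+\frac r{|x-y|}\,u(y)\dd y.
\]
By \eqref{G2}, $\frac12\|A^{-1}u\|_2^2\le\int_\Omega uP\dd x+C$. As in \cite{BM}, Jensen's inequality gives
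\[
e^{\beta P(x)}\le1+\frac1m\int_{\Omega\cap B_r(x)}\Big(\frac r{|x-y|}\Big)^{\beta\kappa m}u(y)\dd y,
\]
so that $\|e^{\beta P}\|_1\le C$. Since $\beta uP\le u\ln u+e^{\beta P}$, we obtain
\[
\Big(1-\frac1\beta\Big)\int_\Omega u\ln u\dd x\le\mf(u)+C\le\ml(0)+C.
\]
Therefore, for each $\varepsilon>0$, there is $N$ such that $\|(u(t)-N)_+\|_1\le\varepsilon$ on $[0,\Tm)$.

Let $T<\Tm$, $Q:=\sup_{[0,T]}\|u\|_\infty$, and $b:=1+\sup_{[0,T]}\|\nabla w\|_\infty$. We insert $u=\min\{u,N\}+(u-N)_+$ in \eqref{wrep} and use \eqref{heat} to find
\[
b\le C+C\int_0^\infty s^{1/2}e^{-cs}\big(N+\min\{Q,\varepsilon s^{-2}\}\big)\dd s\le C(1+N)+C\varepsilon^{3/4}Q^{1/4}.
\]
For $h\in(0,1)$ and $t\le T$, Duhamel's formula for \eqref{s1} on $[(t-h)_+,t]$ gives
\[
\|u(t)\|_\infty\le\|u_0\|_\infty+Ch^{-2}+Ch^{1/2}bQ.
\]
Taking for $h$ a small multiple of $b^{-2}$, we get $Q\le Cb^4\le C(1+N)^4+C\varepsilon^3Q$, with $C$ independent of $\varepsilon$, $N$, and $T$. For small $\varepsilon$, this bounds $Q$ independently of $T$. The comparison principle then bounds $v$ and $w$.
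\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}]
(a) Apply Lemma~\ref{L31} with $m=M$.

(b) Suppose that $\Tm<\infty$. By \eqref{wrep} and \eqref{heat}, $\|\nabla w(t)\|_2\le C+CM\int_0^\infty s^{-1/2}e^{-cs}\dd s$. Hence
\[
\frac{\mathrm d}{\mathrm dt}\int_\Omega\ln u\dd x=\int_\Omega\big(|\nabla\ln u|^2-\nabla\ln u\cdot\nabla w\big)\dd x\ge-\frac14\|\nabla w\|_2^2\ge-C,
\]
and $\int_\Omega\ln u\dd x\ge-C$ on $[\Tm/2,\Tm)$. Choose $r\in(0,1)$ with $|B_r|\le|\Omega|/2$. Since $\ln u\le u$, the integral of $\ln u$ over $\Omega\setminus B_r(x)$ is at least $-C-M$. By Jensen's inequality, $\mu_t(\Omega\setminus B_r(x))\ge c>0$ for all $x\in\bar\Omega$ and $t\in[\Tm/2,\Tm)$. Lemma~\ref{L31} applies with $m=M_c-c$, a contradiction.
\end{proof}

\section{The Liapunov functional on almost stationary states}\label{S4}

For $m,\rho>0$, let $\mc(m,\rho)$ be the set of nonnegative $u\in L_1(\Omega)$ for which the measure $\mu:=u\dd x$, extended by zero outside $\Omega$, satisfies
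\begin{equation}\label{class}
\mu(B_\rho(x))\le2m\quad\text{for }x\in\bar\Omega,\qquad\mu(B_\rho(x))\le m\quad\text{for }x\in\partial\Omega.
\end{equation}
This section is devoted to the following functional inequality.

\begin{proposition}\label{P4}
Let $M>0$, $m\in(0,2M_c)$, and $\rho>0$. There is $C_1\ge1$ such that
\[
\mf(u)\ge-C_1\ln\big(2+\me(u,w)\big)
\]
for all $u,w\in C^1(\bar\Omega)$ with $u>0$ in $\bar\Omega$, $\|u\|_1=M$, and $u\in\mc(m,\rho)$.
\end{proposition}

We fix such a pair $(u,w)$. In this section, $C$ and $c$ denote positive constants depending only on $\Omega,M,m$, and $\rho$. Let $\varrho_0\in(0,d_0/2)$ be the constant, depending only on $\Omega$, which is fixed in Section~\ref{S42}. We set
\[
\varrho_1:=\min\Big\{\varrho_0,\frac\rho{32}\Big\},\qquad R:=\min\Big\{\frac{\varrho_1}{10},\frac1{1+\me(u,w)}\Big\}.
\]
It suffices to prove that $\mf(u)\ge-C\ln(1/R)$. With $\mathbf g:=\nabla(\ln u-w)$ and $\phi:=w-\int_\Omega\Gamma(\cdot,y)u(y)\dd y$, we have, by \eqref{G1},
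\begin{equation}\label{eq}
\nabla\ln u=\int_\Omega\nabla_x\Gamma(\cdot,y)u(y)\dd y+\mathbf g+\nabla\phi,\qquad\int_\Omega u|\mathbf g|^2\dd x+\|\nabla\phi\|_8^2\le\frac CR.
\end{equation}

\subsection{The local scale}

For a small $\varepsilon_0\in(0,1)$ and $x\in\bar\Omega$, we define
\[
\lambda(x):=\max\{r\in(0,R]\,:\,\mu(B_r(x))\le\varepsilon_0\}.
\]
Since $u$ is bounded, $\inf\lambda>0$. If $\lambda(x)<R$, then $\mu(B_{\lambda(x)}(x))=\varepsilon_0$.

\begin{lemma}\label{L42}
There is a choice of $\varepsilon_0$, depending only on $\Omega$, such that for $x\in\bar\Omega$ and $0<r\le\lambda(x)$,
\begin{equation}\label{reg1}
\|u\|_{L_2(\Omega\cap B_{r/4}(x))}\le\frac C{r^2},\qquad\int_\Omega\frac{u(y)}{|x-y|}\dd y\le\frac C{\lambda(x)}.
\end{equation}
If $E\subset\bar\Omega$ has diameter at most $Nr$ and $\lambda\ge r$ in $E$, then
\begin{equation}\label{reg2}
\int_Eu\big(|\mathbf g|+|\nabla\phi|\big)\dd x\le C(N)(rR)^{-1/2}.
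\end{equation}
\end{lemma}

\begin{proof}
Let $\zeta$ be a cutoff function supported in $B_{r/2}(x)$, equal to one in $B_{r/4}(x)$, with $0\le\zeta\le1$ and $|\nabla\zeta|\le C/r$. For $f:=\zeta\sqrt u$, we infer from \eqref{G1} and \eqref{eq} that
\[
2|\nabla f|\le\frac Cr\sqrt u+C_\Omega f\int_{\Omega\cap B_r(x)}\frac{u(y)}{|\cdot-y|}\dd y+f|\mathbf g|+f|\nabla\phi|,
\]
where $C_\Omega$ depends only on $\Omega$. Hardy's inequality $\|f/|\cdot-y|\|_2\le C_\Omega\|f\|_{W_2^1}$ and Minkowski's inequality bound the $L_2$-norm of the second term by $C_\Omega^2\varepsilon_0\|f\|_{W^1_2}$. We choose $\varepsilon_0$ with $C_\Omega^2\varepsilon_0\le1$. Since $\|f\|_2\le1$ and $W^1_2(\Omega)\subset L_4(\Omega)$,
\[
\|f\nabla\phi\|_2\le\|f\|_2^{1/2}\|f\|_4^{1/2}\|\nabla\phi\|_8\le CR^{-1/2}\|f\|_{W_2^1}^{1/2}.
\]
By Young's inequality and $r\le R\le1$, we conclude that $\|f\|_4\le C\|f\|_{W_2^1}\le C/r$. This is the first bound in \eqref{reg1}. The second one follows by splitting the integral at $|x-y|=\lambda(x)/4$ and using the Cauchy--Schwarz inequality.

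Finally, $E$ is covered by $C(N)$ balls of radius $r/4$ centered in $E$. Hence $\|u\|_{L_2(E)}\le C(N)r^{-2}$ and $\|u\|_{L_{8/7}(E)}\le M^{3/4}\|u\|_{L_2(E)}^{1/4}\le C(N)r^{-1/2}$. Now \eqref{reg2} follows from \eqref{eq} and H\"older's inequality.
\end{proof}

Since $\ln_+s\le s$, we also get from \eqref{reg1} that, for $r\in(0,1]$, $x\in\bar\Omega$, and $E\subset\Omega$,
\begin{equation}\label{reg3}
\int_E\ln_+\frac1{|x-y|}\,u(y)\dd y\le\mu(E)\ln\frac1r+\frac{Cr}{\lambda(x)}.
\end{equation}

\subsection{A virial inequality}\label{S42}

We use two kinds of charts $(p,\varrho)$. Each comes with a map $\Phi$, a multiplicity $\sigma$, and a density $U$ on $B_\varrho:=B_\varrho(0)\subset\RR^4$, which is extended by zero outside $B_\varrho$.

An \emph{interior chart} has $p\in\Omega$ and $\varrho\le\min\{\varrho_0,d(p)/2\}$. We set $\sigma:=1$, $\Phi(\xi)=x(\xi):=p+\xi$, and $U:=u\circ\Phi$.

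A \emph{boundary chart} has $p\in\partial\Omega$ and $\varrho\le\varrho_0$. We set $\sigma:=2$ and $\Phi(\xi',\xi_4):=\gamma(\xi')-\xi_4\nn(\gamma(\xi'))$, where $\gamma$ parametrizes $\partial\Omega$ as a graph over its tangent space at $p=\gamma(0)$. Then $D\Phi(0)$ is orthogonal, and $\Phi(\xi',-\xi_4)=\Phi(\xi)^*$ for $\xi_4>0$. We fix $\varrho_0$ so small that $\Phi$ and $\Phi^{-1}$ are $2$-Lipschitz and smooth on $B_{\varrho_0}$ and its image, uniformly in $p$. We set $x(\xi):=\Phi(\xi',|\xi_4|)$ and define $U$ as the even extension in $\xi_4$ of $(u\circ\Phi)|\det D\Phi|$ from $B_\varrho\cap\{\xi_4\ge0\}$.

In both cases, $U$ is Lipschitz continuous in $B_\varrho$ and, for $s\le\varrho$,
\[
B_{s/2}(p)\subset\Phi(B_s)\subset B_{2s}(p),\qquad\int_{B_s}U\dd\xi=\sigma\mu(\Phi(B_s)).
\]
For a Lipschitz vector field $\psi$ on $\RR^4$, we put
\[
k_\psi(\xi,\eta):=\frac{(\psi(\xi)-\psi(\eta))\cdot(\xi-\eta)}{|\xi-\eta|^2},\qquad\mv(\psi):=\int U\dv\psi-\frac\kappa2\iint k_\psi(\xi,\eta)U(\xi)U(\eta).
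\]
The functional $\mv$ is linear, and $|\mv(\psi)|\le C\|D\psi\|_\infty$. For $\psi(\xi)=\theta(|\xi|)\xi$, we have $\dv\psi=4\theta(|\xi|)+|\xi|\theta'(|\xi|)$ and
\begin{equation}\label{k}
k_\psi(\xi,\eta)=\theta(|\xi|)+\big(\theta(|\xi|)-\theta(|\eta|)\big)\frac{\eta\cdot(\xi-\eta)}{|\xi-\eta|^2}.
\end{equation}

\begin{lemma}\label{L43}
If $\psi$ is supported in $\bar B_{\varrho/2}$, then $|\mv(\psi)|\le C\int|\psi|\,Uh\dd\xi$, where
\[
h(\xi):=|\mathbf g(x(\xi))|+|\nabla\phi(x(\xi))|+\frac1\varrho+\frac{|\xi|}{\lambda(x(\xi))}.
\]
\end{lemma}

\begin{proof}
It is enough to show that
\begin{equation}\label{flat}
\Big|\nabla\ln U(\xi)+\kappa\int\frac{\xi-\eta}{|\xi-\eta|^2}U(\eta)\dd\eta\Big|\le Ch(\xi)\qquad\text{for a.e. }\xi\in B_{\varrho/2}.
\end{equation}
Indeed, the claim then follows by multiplying by $U\psi$, integrating by parts, and symmetrizing the double integral.

By \eqref{G1}, the points $y\notin\Phi(B_\varrho)$ contribute at most $C/\varrho$ to the integral in \eqref{eq}. In an interior chart, the same is true of the term $\ln|x-y^*|$, because $y^*\notin\Omega$. This gives \eqref{flat} in that case.

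In a boundary chart, we may assume by symmetry that $\xi_4>0$. The gradient of $\ln|\det D\Phi|$ is bounded, and
\[
\int_{\Omega\cap\Phi(B_\varrho)}\Gamma(\Phi(\xi),y)u(y)\dd y=-\kappa\int\ln|\Phi(\xi)-\Phi(\eta)|\,U(\eta)\dd\eta.
\]
Since $D\Phi(0)$ is orthogonal, Taylor's formula gives
\[
\Big|\nabla_\xi\ln|\Phi(\xi)-\Phi(\eta)|-\frac{\xi-\eta}{|\xi-\eta|^2}\Big|\le C\frac{|\xi|+|\eta|}{|\xi-\eta|}\le C+\frac{C|\xi|}{|\xi-\eta|}.
\]
Finally, by the evenness of $U$ and \eqref{reg1},
\[
\int\frac{U(\eta)}{|\xi-\eta|}\dd\eta\le2\int_{\{\eta_4>0\}}\frac{U(\eta)}{|\xi-\eta|}\dd\eta\le\frac C{\lambda(x(\xi))}.
\]
Together with \eqref{eq}, these estimates yield \eqref{flat}.
\end{proof}

\subsection{Concentration points}

We fix $\bar m$ with $\max\{m,7/\kappa\}<\bar m<8/\kappa=2M_c$. Given $L\ge1$, we set $P(x):=B_{L\lambda(x)}(x)$ and call $x\in\bar\Omega$ a \emph{peak} if
\[
4L\lambda(x)\le R\qquad\text{and}\qquad\lambda\ge\frac{\lambda(x)}2\ \text{ in }\ \bar\Omega\cap P(x).
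\]

\begin{lemma}\label{L44}
There is $L$, depending only on $\Omega,M,m$, and $\rho$, such that each peak $x$ satisfies one of the following:
\begin{enumerate}
\item[(i)] $\mu(P(x))\ge\bar m$;
\item[(ii)] $d(x)\le L\lambda(x)$ and $\mu(P(x))\ge\bar m/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider a chart and numbers $r>0$, $N\ge2$ with $Nr\le\varrho/2$ and $\int_{B_r}U\ge\varepsilon_0$. Let $\theta(s):=\min\{1,\ln_+(Nr/s)/\ln N\}$ and $\psi(\xi):=\theta(|\xi|)\xi$. Then $|s\theta'(s)|\le1/\ln N$. For $|\xi|\ge|\eta|$, we have $|\eta|\ln(|\xi|/|\eta|)\le|\xi-\eta|$, so that $k_\psi\le\theta(|\xi|)+1/\ln N$ by \eqref{k}. As $k_\psi$ is symmetric, it follows that
\[
k_\psi(\xi,\eta)\le\theta(|\xi|)\mathbf 1_{B_{Nr}}(\eta)+\frac1{\ln N}
\]
for all $\xi\ne\eta$. Hence
\[
\mv(\psi)\ge\Big(4-\frac\kappa2\int_{B_{Nr}}U\Big)\int\theta U-\frac C{\ln N}.
\]
Since $\int\theta U\ge\varepsilon_0$, Lemma~\ref{L43} gives
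\begin{equation}\label{rough}
\int_{B_{Nr}}U\ge2M_c-\frac C{\ln N}-CNr\int_{B_{Nr}}Uh.
\end{equation}
We fix $N$ such that the term $C/\ln N$ is at most $(2M_c-\bar m)/2$. Let $N'\ge4N$ and $L\ge4N(N'+1)+N'$. Let $x$ be a peak and write $\lambda=\lambda(x)$.

If $d(x)\ge N'\lambda$, we use the interior chart $(x,N'\lambda/2)$ with $r=\lambda$. By \eqref{reg2} and $\lambda\le R/L$, the last term in \eqref{rough} is at most $CN/N'+C(N)L^{-1/2}$ in absolute value.

If $d(x)<N'\lambda$, we use the boundary chart $(p,\varrho_0)$ at the point $p\in\partial\Omega$ closest to $x$, with $r=2(N'+1)\lambda$. Then $B_\lambda(x)\subset\Phi(B_r)$ and $\Phi(B_{Nr})\subset P(x)$. By \eqref{reg2}, the last term in \eqref{rough} is at most $C(N,N')L^{-1/2}$ in absolute value.

We choose first $N'$ and then $L$ so large that both bounds are at most $(2M_c-\bar m)/2$. Then $\sigma\mu(P(x))\ge\bar m$, which gives (i) in the first case and (ii) in the second.
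\end{proof}

We now use \eqref{class}, recalling that $L\lambda(x)\le R\le\rho/320$ at a peak. A peak of type (i) has $d(x)>\rho/2$, since otherwise $P(x)$ lies in a ball of radius $\rho$ centered on $\partial\Omega$. A peak of type (ii) has $d(x)\le R$. Two peaks at distance at most $\rho/4$ are therefore of the same type, and their balls must intersect. Otherwise, a ball of radius $\rho$ would have mass at least $2\bar m$, or one centered on $\partial\Omega$ would have mass at least $\bar m$.

We select peaks $x_1,x_2,\dots$ successively. Among the peaks whose ball is disjoint from $P(x_1),\dots,P(x_{i-1})$, we choose $x_i$ such that $\lambda(x_i)$ is at most twice the infimum of $\lambda$. The process stops after $k\le2M/\bar m$ steps, possibly with $k=0$. Let $p_i:=x_i$ if $x_i$ is of type (i), and let $p_i$ be the closest boundary point otherwise. We denote by $\Phi_i,\sigma_i,U_i,h_i$ the quantities attached to the chart $(p_i,\varrho_1)$, and set $r_i:=4L\lambda(x_i)$. Then
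\begin{equation}\label{core}
r_i\le R,\qquad\kappa\int_{B_{r_i}}U_i\ge7,\qquad|p_i-p_j|\ge\frac\rho8\quad\text{for }i\ne j.
\end{equation}
In particular, the sets $\Phi_i(B_{\varrho_1})\subset B_{\rho/16}(p_i)$ are pairwise disjoint.

\begin{lemma}\label{L45}
For $x\in\bar\Omega$,
\begin{equation}\label{ell}
\lambda(x)\ge c\,\ell(x),\qquad\ell(x):=\min\big\{R,\ r_1+|x-p_1|,\dots,\ r_k+|x-p_k|\big\}.
\end{equation}
Moreover, for $1\le i\le k$,
\begin{equation}\label{err}
\int_{B_s}|\xi|\,U_ih_i\dd\xi\le C\Big(\frac sR\Big)^{1/2},\qquad r_i\le s\le2R.
\end{equation}
\end{lemma}

\begin{proof}
The bound \eqref{ell} is obvious if $4L\lambda(x)>R$. Otherwise, either $x$ is a peak or $P(x)$ contains a point at which $\lambda$ is less than $\lambda(x)/2$. Iterating, and using $\inf\lambda>0$, we reach a peak $\hat x$ with $\lambda(\hat x)\le\lambda(x)$ and $|\hat x-x|\le2L\lambda(x)$. Let $i$ be the first index for which $P(x_i)$ meets $P(\hat x)$. Then $\lambda(x_i)\le2\lambda(\hat x)$, whence $r_i+|x-p_i|\le15L\lambda(x)$. This proves \eqref{ell}.

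In the $i$th chart, \eqref{core} and \eqref{ell} give $\lambda(x(\xi))\ge c\min\{R,r_i+|\xi|\}$. By \eqref{reg2}, the integral of $U_ih_i$ over $B_{r_i}$ is at most $C(r_iR)^{-1/2}$. For $r_i\le t\le2R$, its integral over $B_{2t}\setminus B_t$ is at most $C(tR)^{-1/2}$. Summing over dyadic annuli yields \eqref{err}.
\end{proof}

\subsection{Decay and mass quantization}

We set
\[
s_i:=\sqrt{r_iR},\qquad\omega_i:=\Omega\cap\Phi_i(B_{s_i}),\qquad m_i:=\mu(\omega_i).
\]

\begin{lemma}\label{L46}
For $1\le i\le k$ and $r_i\le s\le R$,
\begin{gather}
\int_{B_{2s}\setminus B_s}U_i\dd\xi\le C\Big(\frac{r_i}s\Big)^{1/4}+C\Big(\frac sR\Big)^{1/4},\label{tail}\\
|\sigma_im_i-2M_c|\le C\Big(\frac{r_i}R\Big)^{1/8}.\label{quant}
\end{gather}
\end{lemma}

\begin{proof}
We drop the index $i$ from $U_i$ and define
\[
\theta_0(t):=\min\Big\{\frac ts,\frac st\Big\}^{1/4},\qquad\theta_1(t):=\Big(\frac s{\max\{t,R\}}\Big)^{1/4},\qquad\Theta(s):=\int\theta_0(|\xi|)U(\xi)\dd\xi.
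\]
Let $\psi_j(\xi):=\theta_j(|\xi|)\xi$ for $j\in\{0,1\}$. The field $\psi_0-\psi_1$ is supported in $\bar B_R$. By Lemma~\ref{L43} and \eqref{err},
\[
|\mv(\psi_0-\psi_1)|\le C\Big(\frac sR\Big)^{1/4}+C\sum_{j\ge0,\ 2^js\le R}2^{-j/4}\Big(\frac{2^js}R\Big)^{1/2}\le C\Big(\frac sR\Big)^{1/4}.
\]
Since also $\|D\psi_1\|_\infty\le C(s/R)^{1/4}$, we obtain
\begin{equation}\label{V0}
\mv(\psi_0)\ge-C\Big(\frac sR\Big)^{1/4}.
\end{equation}

We next bound $\mv(\psi_0)$ from above. On the one hand, $\dv\psi_0\le\frac{17}4\theta_0$. On the other hand, $t\mapsto t\theta_0(t)$ is increasing, so that $\psi_0$ is the gradient of a convex function and $k_{\psi_0}\ge0$. For $|\eta|<r_i$ and $|\xi|>8r_i$, we have $|\eta|\le|\xi-\eta|/7$, and \eqref{k} gives
\[
k_{\psi_0}(\xi,\eta)\ge\frac67\theta_0(|\xi|)-\Big(\frac{r_i}s\Big)^{1/4}.
\]
Keeping only these pairs and the symmetric ones, and using \eqref{core}, we find
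\[
\frac\kappa2\iint k_{\psi_0}U(\xi)U(\eta)\ge6\int_{\{|\xi|>8r_i\}}\theta_0U-C\Big(\frac{r_i}s\Big)^{1/4}\ge6\Theta(s)-C\Big(\frac{r_i}s\Big)^{1/4}.
\]
Thus $\mv(\psi_0)\le-\frac74\Theta(s)+C(r_i/s)^{1/4}$. Comparing with \eqref{V0}, we conclude that
\begin{equation}\label{Theta}
\Theta(s)\le C\Big(\frac{r_i}s\Big)^{1/4}+C\Big(\frac sR\Big)^{1/4},
\end{equation}
which implies \eqref{tail}.

Now take $s=s_i$ and $\psi(\xi):=\min\{1,(2-|\xi|/s)_+\}\xi$. Then $\dv\psi=4$ in $B_s$ and $k_\psi=1$ in $B_s\times B_s$. For $|\xi|\ge\max\{s,|\eta|\}$,
\[
|\dv\psi(\xi)|+|k_\psi(\xi,\eta)|\le\frac{Cs}{|\xi|}\le C\theta_0(|\xi|).
\]
Since $\int_{B_s}U=\sigma_im_i$, we deduce from Lemma~\ref{L43}, \eqref{err}, and \eqref{Theta} that
\[
\Big|4\sigma_im_i-\frac\kappa2(\sigma_im_i)^2\Big|\le C\Theta(s_i)+C\Big(\frac{s_i}R\Big)^{1/2}\le C\Big(\frac{r_i}R\Big)^{1/8}.
\]
As $\kappa\sigma_im_i\ge7$, this proves \eqref{quant}.
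\end{proof}

\begin{proof}[Proof of Proposition~\ref{P4}]
Let $\omega_0:=\Omega\setminus(\omega_1\cup\dots\cup\omega_k)$. The first term in the right-hand side of \eqref{tail} dominates for $s\le s_i$, and the second one for $s\ge s_i$. Summing over dyadic annuli, we obtain
\begin{equation}\label{mom}
\int_{\omega_i}u\ln\Big(1+\frac{|x-p_i|}{r_i}\Big)\dd x\le C\quad(1\le i\le k),\qquad\int_{\omega_0}u\ln\frac R\ell\dd x\le C.
\end{equation}

We begin with the entropy. In $\omega_i$, $i\ge1$, we use the inequality $u\ln u\ge u\ln f-f$ with $f(x):=r_i^{-4}(1+|x-p_i|/r_i)^{-5}$. The integral of $f$ over $\RR^4$ is an absolute constant, so that \eqref{mom} gives
\begin{equation}\label{ent}
\int_{\omega_i}u\ln u\dd x\ge4m_i\ln\frac1{r_i}-C,\qquad\text{while}\qquad\int_{\omega_0}u\ln u\dd x\ge-\frac{|\Omega|}e.
\end{equation}

We turn to the interaction. For $x,y\in\omega_i$, $i\ge1$, the bound \eqref{G2} gives $G(x,y)\le\sigma_i\kappa\ln_+(1/|x-y|)+C$, because $d(y)\ge\rho/4$ when $\sigma_i=1$. Since $\lambda\ge cr_i$ in $\omega_i$, it follows from \eqref{reg3} that
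\[
\iint_{\omega_i\times\omega_i}G(x,y)u(x)u(y)\dd x\dd y\le\sigma_i\kappa m_i^2\ln\frac1{r_i}+C.
\]
By \eqref{core}, $G\le C$ in $\omega_i\times\omega_j$ for $1\le i<j\le k$. Finally, \eqref{G2}, \eqref{reg3}, and \eqref{ell} imply
\begin{equation}\label{pot}
\int_\Omega G(x,y)u(y)\dd y\le2\kappa M\ln\frac1{\ell(x)}+C,\qquad x\in\Omega.
\end{equation}
By \eqref{mom} and the symmetry of $G$, the pairs with at least one point in $\omega_0$ thus contribute at most $C\ln(1/R)$. Collecting these bounds and using \eqref{quant}, we arrive at
\begin{align*}
\mf(u)&\ge\frac\kappa2\sum_{i=1}^km_i(2M_c-\sigma_im_i)\ln\frac1{r_i}-C\ln\frac1R\\
&\ge-C\sum_{i=1}^k\Big(\frac{r_i}R\Big)^{1/8}\Big(\ln\frac R{r_i}+\ln\frac1R\Big)-C\ln\frac1R\ge-C\ln\frac1R.\qedhere
\end{align*}
\end{proof}

\section{Finite-time blowup for large mass}\label{S5}

Proposition~\ref{P4} forces a solution with very negative energy to dissipate very fast. Its mass then has no time to move, so that the constraint \eqref{class} persists.

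\begin{proposition}\label{P5}
Let $M,K,\rho>0$ and $m\in(0,2M_c)$. There are positive constants $\Lambda,C,c$, depending only on these numbers and on $\Omega,\tau_1,\tau_2$, with the following property. If $(u_0,v_0,w_0)\in\mi_M$ satisfies
\[
u_0\in\mc(m,\rho),\qquad\|v_0\|_1\le K,\qquad\ml(0)\le-\Lambda,
\]
then
\begin{equation}\label{life}
\Tm+\int_0^{\Tm}\sqrt\md\le Ce^{c\ml(0)}.
\end{equation}
\end{proposition}

\begin{proof}
Fix $m'\in(m,2M_c)$ and $\delta_0:=\rho(m'-m)/(2\sqrt M)$. We set
\[
T_*:=\sup\Big\{t<\Tm\,:\,\int_0^t\sqrt\md\le\delta_0\Big\},\qquad Y(t):=\int_0^t\md=\ml(0)-\ml(t).
\]
By \eqref{balls}, $u(t)\in\mc(m',\rho/2)$ for $t<T_*$. Let $C_1$ be the corresponding constant in Proposition~\ref{P4}, and assume that $a:=e^{-\ml(0)/C_1}\ge4$. By \eqref{LF},
\[
\me(u(t),w(t))\ge ae^{Y(t)/C_1}-2\ge\frac a2e^{Y(t)/C_1},\qquad t\in(0,T_*).
\]
For integers $n\ge0$, let $a_n:=ae^{n/C_1}$ and $J_n:=\{t\in(0,T_*):n\le Y(t)<n+1\}$. These intervals cover $(0,T_*)$. Lemma~\ref{L22} with $s=a_n^{-2/5}$ gives
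\[
\frac{a_n}2\big|J_n\cap(a_n^{-2/5},\infty)\big|\le C\big(a_n^{3/5}+n+1\big)\le Ca_n^{3/5}.
\]
Hence $|J_n|\le Ca_n^{-2/5}$. Since $\int_{J_n}\md\le1$, we also have $\int_{J_n}\sqrt\md\le Ca_n^{-1/5}$. Summing over $n$, we obtain
\[
T_*\le Ca^{-2/5},\qquad\int_0^{T_*}\sqrt\md\le Ca^{-1/5}.
\]
If $\Lambda$ is large enough, the last bound is less than $\delta_0$. Then $T_*=\Tm$, and \eqref{life} follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
Let $\sigma:=2$ if $p\in\partial\Omega$ and $\sigma:=1$ otherwise. Choose $M_1<M$ and $m$ such that
\[
M_c<\frac{\sigma M_1}2<m<2M_c.
\]
Let $f\in C_c^\infty(\Omega)$ be a probability density. For small $\eta>0$, let $f_\eta\in C_c^\infty(\Omega\cap B_\eta(p))$ be a probability density with $f_\eta\le C\eta^{-4}$. We set
\begin{equation}\label{data}
u_\eta:=M_1f_\eta+(M-M_1)f,\qquad v_\eta:=A^{-1}u_\eta,\qquad w_\eta:=A^{-2}u_\eta.
\end{equation}
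This triple belongs to $\mi_M$, and $\|v_\eta\|_1=M$. By \eqref{LF}, \eqref{G3}, and the nonnegativity of $G$,
\begin{equation}\label{low}
\ml(u_\eta,v_\eta,w_\eta)=\mf(u_\eta)\le M_1\Big(4-\frac{\sigma\kappa M_1}2\Big)\ln\frac1\eta+C\longrightarrow-\infty\qquad\text{as }\eta\to0.
\end{equation}

Choose $\rho\in(0,\delta/4)$, with $\rho<d(p)/2$ if $p\in\Omega$, so small that $(M-M_1)f$ has mass less than $\min\{m-\sigma M_1/2,M_c/2\}$ in every ball of radius $2\rho$. Let $\eta<\rho$. Then all data in a sufficiently small neighborhood of $(u_\eta,v_\eta,w_\eta)$ in $\mi_M$ satisfy
\[
u_0\in\mc(m,\rho),\qquad\|v_0\|_1\le M+1,\qquad\ml(0)\le\mf(u_\eta)+1,
\]
as well as $\mu_0(B_{2\rho}(x))\le M_c/2$ for $x\notin B_\delta(p)$. For small $\eta$, Proposition~\ref{P5} shows that these data satisfy $\Tm<\delta$ and $\int_0^{\Tm}\sqrt\md<\rho M_c/(2\sqrt M)$.

By \eqref{flux}, $u(t)$ converges weakly to a measure $\mu_{\Tm}$ as $t\to\Tm$, and \eqref{balls} remains valid when $s$ or $t$ equals $\Tm$. Suppose that all atoms of $\mu_{\Tm}$ have mass less than $M_c$. By compactness, there is then $r\in(0,1)$ such that $\sup_x\mu_{\Tm}(B_{2r}(x))<M_c$. By \eqref{balls}, the assumption of Lemma~\ref{L31} holds for $t_0$ close to $\Tm$, which is impossible. So there is an atom of mass at least $M_c$. It lies in $B_\delta(p)$, because \eqref{balls} gives $\mu_{\Tm}(B_\rho(x))<M_c$ for $x\notin B_\delta(p)$.
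\end{proof}

\section{Global solutions for intermediate values of $M$}\label{S6}

In this section, $M\in(M_c,2M_c)$. Every nonnegative function with mass $M$ then belongs to $\mc(M,1)$, and we use Section~\ref{S4} with $m=M$ and $\rho=1$. We first show that almost stationary states cannot concentrate.

\begin{lemma}\label{L61}
Let $u_n,w_n\in C^1(\bar\Omega)$ satisfy $u_n>0$ in $\bar\Omega$, $\|u_n\|_1=M$, and $\me(u_n,w_n)\to0$. Then $(u_n)$ is bounded in $L_2(\Omega)$, and $\liminf_n\mf(u_n)\ge\inf_{\ms_M}\ml$.
\end{lemma}

\begin{proof}
We may pass to subsequences. For large $n$, the radius $R=\varrho_1/10$ does not depend on $n$. Also, $w_n-A^{-2}u_n\to0$ uniformly, so that $w_n\ge-1$. The functions $f_n:=(u_ne^{-w_n})^{1/2}$ are therefore bounded in $L_2(\Omega)$ and satisfy
\[
\frac4e\|\nabla f_n\|_2^2\le\int_\Omega u_n|\nabla(\ln u_n-w_n)|^2\dd x\longrightarrow0.
\]
By Poincar\'e's inequality, we may assume that $f_n$ converges to a constant $f_*$ in $L_2(\Omega)$ and almost everywhere.

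Suppose that $\|u_n\|_2\to\infty$. We use the notation of Section~\ref{S4} without indicating the dependence on $n$. By \eqref{reg1}, $\inf\lambda\to0$. Since $\bar m>M$, there is no peak of type (i), and $k\le1$. By \eqref{ell}, we must have $k=1$, $\sigma_1=2$, and $r_1\to0$. We may assume that $p_1\to p\in\partial\Omega$. The set $\omega_1$ shrinks to $p$, and $m_1\to M_c$ by \eqref{quant}. Hence \eqref{G3} gives
\[
\liminf_{n\to\infty}w_n(x)\ge8\ln\frac1{|x-p|}-C,\qquad x\in\Omega.
\]
Since $\int_\Omega f_n^2e^{w_n}\dd x=M$ and $|x-p|^{-8}$ is not integrable in $\Omega$, Fatou's lemma forces $f_*=0$.

Fix $s\in(0,R)$. By \eqref{pot}, $w_n\le C(s)$ in $\Omega\setminus\Phi_1(B_s)$. The mass of $u_n$ in this set is at most $e^{C(s)}\|f_n\|_2^2$ and thus tends to zero. By \eqref{tail}, the mass of $u_n$ in $\Omega\cap\Phi_1(B_s)$ is at most $m_1+C(s/R)^{1/4}$. Letting first $n\to\infty$ and then $s\to0$, we get $M\le M_c$, a contradiction.

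So $(u_n)$ is bounded in $L_2(\Omega)$, and we may assume that it converges weakly to some $u_*$. Then $A^{-1}u_n\to A^{-1}u_*$ in $L_2(\Omega)$ and $w_n\to w_*:=A^{-2}u_*$ uniformly. Consequently $u_*=f_*^2e^{w_*}$, and $(u_*,A^{-1}u_*,w_*)\in\ms_M$ by elliptic regularity. The last assertion follows from \eqref{LF} and the weak lower semicontinuity of the entropy.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T3}]
Let $\Tm=\infty$. In view of \eqref{vL1}, we may apply Proposition~\ref{P5} with any $t>0$ as initial time and with constants independent of $t$. It follows that $\ml(t)>-\Lambda$ for all $t>0$. Hence $\int_0^\infty\md<\infty$, and $\int_1^\infty\me(u,w)<\infty$ by Lemma~\ref{L22}. We choose $t_n\in[n,n+1]$ with $\me(u(t_n),w(t_n))\to0$.

(a) By Lemma~\ref{L61}, $(u(t_n))$ is bounded in $L_2(\Omega)$. So there is $r\in(0,1)$ such that $\mu_{t_n}(B_{2r}(x))\le M_c/4$ for all $n$ and $x$. Since $\int_n^{n+2}\sqrt\md\to0$, we deduce from \eqref{balls} that $\mu_t(B_r(x))\le M_c/2$ for all $x$ and all large $t$. Lemma~\ref{L31} gives the claim.

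(b) The set $\ms_M$ contains a constant solution. Its elements satisfy $\me=0$ by \eqref{dL}, so that $\Lambda_M\ge-C_1\ln2$ by Proposition~\ref{P4}. If $\Tm=\infty$, then \eqref{LF}, \eqref{dL}, and Lemma~\ref{L61} give $\ml(0)\ge\liminf_n\mf(u(t_n))\ge\Lambda_M$.
\end{proof}

\section{Mixed boundary conditions and the whole space}\label{S7}

We now let $A$ be the realization of $\mathrm{id}-\Delta$ with Dirichlet conditions, or on $\RR^4$, and let $G$ be the kernel of $A^{-2}$. The estimates \eqref{heat} and \eqref{vL1} remain true. So do Lemmas~\ref{L21} and~\ref{L22}, whose proofs use only these estimates and integrations by parts with vanishing boundary terms. The Neumann Green function enters the proof of Proposition~\ref{P4} only through \eqref{G1}, \eqref{G2}, and \eqref{flat}. In both settings of Theorem~\ref{T4}, we replace \eqref{G2} by
\begin{equation}\label{G4}
0\le G(x,y)\le\kappa K_0(|x-y|)\le\kappa\ln_+\frac1{|x-y|}+C.
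\end{equation}
Here $K_0$ is the modified Bessel function, $\kappa K_0(|x-y|)$ is the kernel of $A^{-2}$ on $\RR^4$, and the Dirichlet case follows from the maximum principle. We use the data \eqref{data} with $p\in\Omega$ and $\sigma=1$. They satisfy $\|v_\eta\|_1\le M$. They also satisfy \eqref{low}, since $G(x,y)\ge\kappa\ln(1/|x-y|)-C$ for $x$ and $y$ near $p$.

\begin{proof}[Proof of Theorem~\ref{T4}]
(a) Local well-posedness, with the same extensibility criterion, is established in \cite{FS17}. Integrating the Gaussian bound for the gradient of the heat kernel gives $|\nabla_xG(x,y)|\le C_\Omega/|x-y|$. Given $\rho>0$, we define
\[
\Gamma(x,y):=-\kappa\ln|x-y|\quad\text{if }d(y)\ge\frac\rho4,\qquad\Gamma(x,y):=G(x,y)\quad\text{otherwise}.
\]
For $d(y)\ge\rho/4$, the functions $E_1$ and $E$ in the proof of Lemma~\ref{L23} solve the same equations as before, now with uniformly smooth Dirichlet data. Hence the first bound in \eqref{G1} holds with a constant depending also on $\rho$. The second one holds with a constant depending only on $\Omega$. Thus Lemma~\ref{L42} is valid, and $\varepsilon_0$ does not depend on $\rho$.

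We add to \eqref{class} the requirement that $\mu(B_\rho(x))\le\varepsilon_0$ for $x\in\partial\Omega$. Then $\lambda(x)=R$ whenever $d(x)\le\rho/2$, so that every peak has $d(x)>\rho/2$. Only the first case in the proof of Lemma~\ref{L44} occurs, and all charts used are interior charts with $d(p)>\rho/2$ and $\varrho\le\rho/32$. In such a chart, $\Gamma(x,y)=-\kappa\ln|x-y|$ for $y\in\Phi(B_\varrho)$, which gives \eqref{flat}. The remainder of the proof of Proposition~\ref{P4} is unchanged.

For small $\rho$ and $\eta<\rho$, the function $u_\eta$ vanishes within distance $\rho$ of $\partial\Omega$. If we decrease $\delta_0$ in the proof of Proposition~\ref{P5} so that $2\sqrt M\delta_0/\rho\le\varepsilon_0$, then \eqref{balls} shows that the additional requirement holds with radius $\rho/2$ on $[0,T_*)$. That proof and \eqref{low} give $\Tm<\infty$ for small $\eta$.

(b) The data \eqref{data} belong to the Schwartz class. A contraction argument for $u$ in $L_1\cap L_\infty$, based on \eqref{heat} and \eqref{wrep}, yields a unique maximal solution, which exists as long as $u$ stays bounded; see \cite{HL} for the local theory in larger spaces. On compact subintervals of $[0,\Tm)$, $u$ solves a linear parabolic equation with bounded smooth coefficients, and the solution remains in the Schwartz class. Since $u\ge0$, we have
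\[
\frac{|\nabla u(x)|^2}{u(x)}\le C\sup_{B_1(x)}\big(u+|D^2u|\big),
\]
so that $|\nabla u|^2/u$ decays rapidly as well. This justifies Lemma~\ref{L21}, after replacing $\ln u$ by $\ln(u+\varepsilon)$ and letting $\varepsilon\to0$.

We take $\Gamma(x,y):=\kappa\ln_+(1/|x-y|)$ and $\varrho_0:=1/4$. The difference $K_0(|x|)-\ln_+(1/|x|)$ is Lipschitz continuous and decays exponentially together with its gradient. Hence \eqref{G1} holds, and so does \eqref{flat} in interior charts, which are the only ones. The proof of Proposition~\ref{P4} uses $|\Omega|<\infty$ only in \eqref{ent}. There we now write
\[
\int_{\omega_0}u\ln u\dd x\ge-\int_{\RR^4}|x|u\dd x-\int_{\RR^4}e^{-|x|}\dd x.
\]
Proposition~\ref{P4} therefore holds with a constant depending also on an upper bound for the first moment of $u$. The first moment of $u_\eta$ is bounded uniformly in $\eta$. By \eqref{flux} with $\zeta(x)=|x|$, the first moment of $u(t)$ increases by at most $\sqrt M\delta_0$ on $[0,T_*)$. The proof of Proposition~\ref{P5} and \eqref{low} again give $\Tm<\infty$ for small $\eta$.
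\end{proof}

\end{document}
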